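\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb,fullpage,enumerate}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\DeclareMathOperator{\nr}{nr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\vol}{vol}

\title{Sup norms of Maass forms in the depth aspect: the exponent $1/5$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a Maass newform of level $N$ and bounded eigenvalue on a quaternion division algebra has sup norm $O(N^{1/5+\epsilon})$, up to a fixed power of the product of the primes dividing $N$. When $N$ is a growing power of a fixed prime, the local bound has exponent $1/4$ and the best previous exponent was $5/24$. The proof replaces amplification by the theta correspondence and a $p$-adic van der Corput argument.
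\end{abstract}

\maketitle

\section{Introduction}

Let $\phi$ be an $L^2$-normalised Maass newform of level $N$ and bounded eigenvalue on an indefinite quaternion division algebra over $\Q$. Marshall \cite{M} proved the local bound $\|\phi\|_\infty \ll N_0^{1/2+\epsilon}$, where $N_0$ is the least integer with $N \mid N_0^2$. Saha \cite{Sa} obtained $N^{1/24+\epsilon}N_0^{5/12}$, and for squarefree $N$ Khayutin, Nelson and Steiner \cite{KNS} obtained $N^{1/4+\epsilon}$.

In the depth aspect, where $N$ is a high power of a fixed prime, the local bound is $N^{1/4}$. Hu and Saha \cite{HS} lowered the exponent to $5/24$, with polynomial dependence on the primes dividing $N$, and Assing and Toma \cite{AT} reached the same exponent on $GL_2$. These results are proved by amplification, and match the bound of Iwaniec and Sarnak \cite{IS} in the eigenvalue aspect. Our theorem goes below this exponent.

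\begin{theorem}\label{main}
Let $D/\Q$ be an indefinite quaternion division algebra of discriminant $d_D$, and let $N$ be prime to $2d_D$. Let $\phi$ be an $L^2$-normalised newform of level $K_0(N)$ on $PGL_1(D)$, spherical at infinity with spectral parameter $|t| \le A$. There is an absolute constant $C$ such that
\[
\|\phi\|_\infty \ll_{D,A,\epsilon} N^{1/5+\epsilon} \prod_{p \mid N} p^{C}.
\]
\end{theorem}

In particular, $\|\phi\|_\infty \ll_{D,A,p,\epsilon} N^{1/5+\epsilon}$ when $N = p^n$. There is no condition on the local components of $\phi$ at the primes dividing $N$. As in \cite{HS}, the bound is only of interest when the product of these primes is small.

The proof runs as follows. We write $\phi$ as a sum of about $Q \approx N^{1/5}$ translates of a vector $v$ on which a fairly large compact group acts by a character. The square $v^2$ is again an eigenvector, so its spectral expansion involves only about $N/Q^2$ representations $\sigma$. The theta correspondence bounds the $L^2$ norm of $v^2$ sharply, provided each $\sigma$ is weighted by $L(1/2,\sigma)^{-1}$. By Cauchy--Schwarz we are left with a pre-trace formula weighted by $L(1/2,\sigma)$. Its geometric side is a character sum over a lattice of rank four, in which we save a factor $Q^{1/2}$. The outcome is essentially $\|\phi\|_\infty^4 \ll N/Q$.

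Several ingredients come from earlier work. The vector $v$ is a less localised version of the vectors in \cite{HNS,N3}; see also \cite{AT}. Theta kernels were applied to sup norms in \cite{KS,KNS}. Splitting the kernel into unary and ternary parts, and then applying the Rallis inner product formula, is Nelson's method for quantum variance \cite{N2}. He also uses a pointwise bound on the unary part in \cite{N4}. Through the triple product formula, Proposition \ref{theta} is a relative of the first moment estimate in \cite{BKY}. Our character sum is a twisted Epstein zeta function, to be compared with \cite{B}, and the non-archimedean van der Corput method is developed in \cite{HB,Mi}.

The vector $v$ exists for $Q$ as large as $N^{1/4}$, so the natural limit of the method is the exponent $3/16$. To reach it one would have to save a full factor $Q$ in the character sum, which we have not been able to do.

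\section{Notation}

\subsection{Adelic groups}

Let $G = PGL_1(D)$ and $X = G(\Q) \backslash G(\A)$. Write $\nr$ for the reduced norm and $D^0$ for the elements of trace zero. Fix a maximal order $\cO$, and identify $\cO_p$ with $M_2(\Z_p)$ for $p \nmid d_D$ and $D_\infty$ with $M_2(\R)$. Let $K_p \subset G_p$ be the image of $\cO_p^\times$, and let $K_\infty = PO(2)$. We give each $K_p$ mass 1 and fix a Haar measure on $G_\infty$. Put
\[
n(u) = \begin{pmatrix} 1 & u \\ 0 & 1 \end{pmatrix}, \qquad a(y) = \begin{pmatrix} y & 0 \\ 0 & 1 \end{pmatrix}.
\]
Let $\psi$ be the character of $\A/\Q$ with $\psi_\infty(x) = e^{2\pi i x}$.

Let $\rad(N) = \prod_{p \mid N} p$. We write $x \lesssim y$ for $x \ll_{D,A,\epsilon} N^\epsilon \rad(N)^{O(1)} y$ with an absolute exponent, and $x \approx y$ for $x \lesssim y \lesssim x$. Let $M$ be the largest integer with $M^{40} \mid N$, and put
\[
N = M^{40} N', \qquad Q = M^8.
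\]
Then $N' \lesssim 1$. If $M = 1$ the Theorem follows from \cite{M}, so we assume $M > 1$. Let $S$ be the set of primes dividing $2d_DN$, and let $S'$ consist of those not dividing $M$. Put $\Z_M = \prod_{p \mid M} \Z_p$. For $p \mid M$, {\it the letter $m$ always denotes the $p$-part of $M$}. We set $e_p(x) = \psi_p(x/M^{20})$, a character of conductor $m^{20}$, and $e = \prod_{p \mid M} e_p$. Subsets of $\Z_p^k$ and $\Z_M^k$ carry the additive Haar measure.

\subsection{Newforms}

The group $K_0(N)$ is the image of $\widehat R^\times$, where $R \subset \cO$ is an Eichler order of level $N$. A spherical newform of level $K_0(N)$ is a vector fixed by $K_\infty K_0(N)$ in an automorphic representation $\pi$ of $G$ whose conductor away from $d_D$ is $N$. It is unique up to scaling. As $\pi$ is self-dual, we may take $\phi$ to be real. After translating $\phi$, we may assume that
\[
R_p = \begin{pmatrix} \Z_p & m^{20}\Z_p \\ m^{20}N'\Z_p & \Z_p \end{pmatrix} \quad \text{for } p \mid M.
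\]

If $\sigma$ is an infinite dimensional automorphic representation of $G$ that is spherical outside $S$, we write $t_\sigma$ for its spectral parameter and $L^S(s,\sigma) = \sum \lambda_\sigma(n) n^{-s}$ for its partial $L$-function. We have $L^S(1/2,\sigma) \ge 0$ by \cite{G}, since the omitted Euler factors are positive.

\subsection{The Harish-Chandra transform}

We write $\widehat k$ for the Harish-Chandra transform of a $K_\infty$-biinvariant function $k$.

\begin{lemma}\label{HC}
There is a $K_\infty$-biinvariant $k_\infty \in C_0^\infty(G_\infty)$ with $\widehat k_\infty(t) \ge \exp(-|t|)$ for $t \in \R \cup [0,i/2]$.
\end{lemma}

\begin{proof}
Take a nonzero even $w \in C_0^\infty(\R)$ with $w \ge 0$ and $\widehat w \ge 0$. The Fourier transform of $w(x)/(1+x^2)$ is positive on $i\R$. On $\R$ it is a positive multiple of the convolution of $\widehat w$ with $\exp(-|t|)$. Now rescale and apply the Paley--Wiener theorem.
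\end{proof}

\subsection{Coordinates at the primes dividing $M$}\label{coords}

Let $p \mid M$, and suppose we are given $\Delta \in N'\Z_p^\times$ and $\kappa \in \Z_p^\times$. Write
\[
[\alpha,\delta;b,c] = \begin{pmatrix} \alpha & b \\ \Delta c & \delta \end{pmatrix}, \qquad \iota = [0,0;1,1],
\]
so that $\iota^2 = \Delta$. Let $E = \Z_p[\iota]$, and put $\Im(z_0 + z_1\iota) = z_1$. Define
\[
\Gamma = \{ z_0 + z_1\iota : z_0 \in \Z_p^\times, \ z_1 \in m^4\Z_p \}, \qquad \cL(z) = \Im \log(z/z_0).
\]
Then $\cL$ is an isomorphism from $\Gamma/\Z_p^\times$ to $m^4\Z_p$. For $\gamma = [\alpha,\delta;b,c]$ with coordinates in $\Z_p$, and $r,s \in \Z_p^\times$, put
\[
\gamma_0 = \frac{\alpha r + \delta/r}{2}, \quad \gamma_0' = \frac{\alpha r - \delta/r}{2}, \quad \gamma_1 = \frac{bs + c/s}{2}, \quad \gamma_1' = \frac{bs - c/s}{2}.
\]
The dependence on $r$ and $s$ is suppressed. Define
\[
\Omega_{r,s}(\gamma) = e_p(\kappa \cL(\gamma_0 + \gamma_1\iota)) \quad \text{if} \quad \gamma_0 + \gamma_1\iota \in \Gamma, \quad m^8 \mid \gamma_0', \quad m^{12} \mid \gamma_1',
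\]
and $\Omega_{r,s}(\gamma) = 0$ otherwise. For $r,s \in \Z_M^\times$ we use the same symbol for the product over $p \mid M$. The perfect pairing
\[
\langle \gamma,\eta \rangle = \gamma_0\eta_0 - \gamma_0'\eta_0' + \gamma_1\eta_1 - \gamma_1'\eta_1'
\]
does not depend on $r$ or $s$.

We shall often use the following two facts, and their analogues for $s$. Here $(x,y,\ldots)$ denotes the largest power of $p$ dividing all of $x,y,\ldots$.
\begin{enumerate}[(F1)]
\item If $d$ is a power of $p$, the $r$ with $d \mid \gamma_0'$ lie in at most two classes modulo $d/(\alpha,\delta,d)$. The same holds for the $r$ with $d \mid \gamma_0$.
\item Replacing $r$ by $r(1+\rho)$, with $p \mid \rho$, changes $\gamma_0$ by $\rho\gamma_0'$ and $\gamma_0'$ by $\rho\gamma_0$, up to multiples of $\rho^2(\alpha,\delta)$.
\end{enumerate}

\section{Proof of Theorem \ref{main}}

Let $v(x)$ be the average of $e(-u)\phi(xn(u))$ over $u \in M^{12}\Z_M$. By Lemma \ref{local} below,
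\begin{equation}\label{decomp}
\phi(x) = \sum_{y \in (\Z/Q\Z)^\times} v(xa(y)),
\end{equation}
where $y$ is lifted to $\Z_M^\times$. By the same lemma, we may choose $\Delta$ and $\kappa$ at each $p \mid M$ so that the support $J$ of $\Omega_{1,1}$ is a group acting on $v^2$ by the character $\overline{\Omega}_{1,1}$.

Let $\cH \subset L^2(X)$ be the space of functions that transform by this character, and are fixed by $K_\infty$ and by $R_p^\times$ for $p \nmid M$. Write $\cH = \bigoplus \cH_\sigma$ with $\cH_\sigma = \cH \cap \sigma$. Every $\sigma$ that occurs is infinite dimensional, because $\Omega_{1,1}$ is nontrivial on $n(M^{12}\Z_M)$. We deduce the Theorem from two propositions, proved in \S\ref{sectheta} and \S\ref{secsum}.

\begin{prop}\label{theta}
There are $C_\sigma \ge 0$ with $\sum_\sigma C_\sigma \lesssim Q^{-2}$ such that the projection of $v^2$ to $\cH_\sigma$ satisfies
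\[
\|(v^2)_\sigma\|_2^2 \le C_\sigma \, \widehat k_\infty(t_\sigma) L^S(1/2,\sigma).
\]
\end{prop}

Call a Schwartz function on $\R^4$ {\it admissible} if each of its seminorms is $\ll \rad(N)^{O(1)}$, with constants depending on the seminorm. Only a bounded number of seminorms will be used.

\begin{prop}\label{sum}
Give $\Z^4$ coordinates $[\alpha,\delta;b,c]$ through any linear automorphism of $\Z_M^4$, and let $\Delta$ and $\kappa$ be arbitrary as in \S\ref{coords}. Let $W$ be admissible. Let $\beta$ be a function on $\Z^4$ with $|\beta| \le 1$ and period $B \ll \rad(N)^{O(1)}$ prime to $M$. Then for every $Y > 0$,
\[
\iint_{(\Z_M^\times)^2} \Big| \sum_{\gamma \in \Z^4} W(\gamma/Y) \beta(\gamma) \Omega_{r,s}(\gamma) \Big| \, dr \, ds \lesssim \frac{Y^2}{Q}.
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{main}]
Splitting (\ref{decomp}) into square classes and applying Cauchy--Schwarz gives
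\[
\|\phi\|_\infty^2 \lesssim Q^2 \sup_{x \in X} \int_{\Z_M^\times} |v(xa(w^2))|^2 \, dw.
\]
Fix $x$. By strong approximation and the compactness of $X$, we may assume that $x_p \in K_p$ for all $p$ and that $x_\infty$ lies in a fixed compact set. The integral equals $\ell(v^2)$, where
\[
\ell(\varphi) = \int_{\Z_M^\times} \varepsilon(w) \varphi(xa(w^2)) \, dw
\]
for a suitable function $\varepsilon$ of absolute value 1. Expanding $v^2$ spectrally and using Proposition \ref{theta} gives $|\ell(v^2)|^2 \lesssim Q^{-2} \mathcal M$, where
\[
\mathcal M = \sum_\sigma \widehat k_\infty(t_\sigma) L^S(1/2,\sigma) \sum_\varphi |\ell(\varphi)|^2
\]
and $\varphi$ runs over an orthonormal basis of $\cH_\sigma$. It suffices to show that $\mathcal M \lesssim M^{16}$, for then $\|\phi\|_\infty^4 \lesssim Q^2 M^{16} = M^{32} \le N^{4/5}$.

Let $\varrho_0$ be a smooth function equal to 1 on $[0,1]$ and to 0 on $[2,\infty)$, and let $\varrho(y) = \varrho_0(y) - \varrho_0(2y)$. Each $\sigma$ has conductor $\ll N^{O(1)}$, so Mellin inversion and the functional equation give
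\[
L^S(1/2,\sigma) = \sum_{0 \le j \le j_0} \sum_n \frac{\lambda_\sigma(n)}{n^{1/2}} \varrho(n/2^j) + O\big( 2^{-j_0} (N(1+|t_\sigma|))^{O(1)} \big).
\]
If $j_0$ is a large multiple of $\log N$, the error contributes $O(1)$ to $\mathcal M$. We may therefore consider a single $j$, and we put $Y^2 = 2^j$.

For $n$ prime to $S$, take the test function on $G(\A)$ whose factors are $k_\infty$ at infinity, $\Omega_{1,1}$ at $p \mid M$, the characteristic function of the image of $R_p^\times$ at $p \in S'$, and that of the image of $\{ g \in \cO_p : \nr g \in n\Z_p^\times \}$ at $p \notin S$. It annihilates $\cH^\perp$ and acts on $\cH_\sigma$ by $\mathcal V \, \widehat k_\infty(t_\sigma) n^{1/2} \lambda_\sigma(n)$, where $\mathcal V \approx \vol(J) \approx M^{-24}$. By the pre-trace formula, the contribution of $j$ to $\mathcal M$ is
\[
\frac{1}{2\mathcal V Y^2} \iint \varepsilon(w) \overline{\varepsilon(w')} \sum_{\gamma \in \Lambda} W(\gamma/Y) \beta(\gamma) \, \Omega_{1,1}\big( a(w^{-2}) x^{-1} \gamma x \, a(w'^2) \big) \, dw \, dw'.
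\]
Here
\[
W(\gamma) = \varrho(|\nr\gamma|) \, |\nr\gamma|^{-1} k_\infty(x_\infty^{-1}\gamma x_\infty),
\]
the function $\beta$ detects the conditions $x_p^{-1}\gamma x_p \in R_p^\times$ for $p \in S'$, and $\Lambda$ is the lattice of $\gamma \in \cO$ for which $x_p^{-1}\gamma x_p$ has integral coordinates at all $p \mid M$. We use these as the coordinates on $\Lambda$. As $[\cO:\Lambda] \le N'$, a reduced basis identifies $\Lambda$ with $\Z^4$ in such a way that $W$ is admissible. The function $\beta$ has period $2d_D\prod_{p \in S'} N_p$, where $N_p$ is the $p$-part of $N$. Finally,
\[
a(w^{-2}) [\alpha,\delta;b,c] a(w'^2) = r \, [\alpha r, \delta/r; bs, c/s], \qquad r = w'/w, \quad s = 1/ww',
\]
and the map $(w,w') \mapsto (r,s)$ is two-to-one onto its image at each prime. Proposition \ref{sum} therefore bounds the contribution by $\lesssim \mathcal V^{-1} Q^{-1} \approx M^{16}$.
\end{proof}

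\begin{lemma}\label{local}
Equation (\ref{decomp}) holds. For each $p \mid M$ there are $\Delta$ and $\kappa$ such that the support $J_p$ of $\Omega_{1,1}$ at $p$ is a group, which acts on $v^2$ by the character $\overline\Omega_{1,1}$.
\end{lemma}

\begin{proof}
Start with $\Delta = N'$. Let $\mathcal R$ be the order defined by $\alpha,\delta \in \Z_p$ and $b,c \in m^4\Z_p$, and let $\cU = 1 + m^8\mathcal R$. The form $\phi$ is fixed by $1 + m^{16}\mathcal R$ and by the diagonal elements of $\cU$, and $\cU/(1+m^{16}\mathcal R) \simeq \mathcal R/m^8\mathcal R$. Hence $\phi$ is a sum of eigenvectors for $\cU$, with characters $e_p(\xi_1 b + \xi_2 c)$ indexed by $\xi_1,\xi_2$ modulo $m^8$.

The group $a(\Z_p^\times)$ permutes these components, with orbits $\{(y\xi_1,\xi_2/y)\}$. The sum over one orbit is fixed by $R_p^\times$, so uniqueness of the newvector shows that only one orbit occurs. If $p$ divided $\xi_1$ or $\xi_2$, then $\phi$ would be fixed by the units of an Eichler order of level $N/p$. Thus the orbit contains a unique pair $(1,\xi)$, with $\xi$ a unit, and the average defining $v$ picks out this component. This proves (\ref{decomp}). The $(1,\xi)$-eigenspace in $\pi_p$ is a line, because summing over translates by $a(y)$ maps it injectively to the line of newvectors.

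Now take $\Delta = N'/\xi$. The character of $\cU$ becomes $e_p(b+c)$, that is, $1 + Z \mapsto e_p(\tr(\iota^{-1}Z))$. The group $\Gamma$ normalises $\cU$ and fixes this character. Therefore $J_p = \Gamma\cU$ is a group and acts on $v$ by a character $\chi$, trivial on scalars. On $\Gamma$ we have $\chi = e_p(\kappa_0\cL)$ for some $\kappa_0$, and restricting to $\Gamma \cap \cU$ gives $\kappa_0 \equiv 2 \pmod{m^8}$.

For $\gamma \in J_p$, write $\gamma = z + Z$ with $z = \gamma_0 + \gamma_1\iota$ and $r = s = 1$. Then $Z \in m^8\mathcal R$ anticommutes with $\iota$, so $\tr(\iota^{-1}z^{-1}Z) = 0$ and $\chi(\gamma) = \chi(z)$. We may take $\kappa = -2\kappa_0$.
\end{proof}

\section{Proof of Proposition \ref{theta}}\label{sectheta}

Inner products on $SL_2(\Q) \backslash SL_2(\A)$ and its metaplectic cover use the probability measure. Let $\omega$ be the Weil representation attached to $(D,\nr)$ and $\psi$. Thus $n(u)$ multiplies $\Phi(\gamma)$ by $\psi(u\nr\gamma)$, and $\mathrm{diag}(y,y^{-1})$ sends it to $|y|^2\Phi(y\gamma)$. For $x,x' \in D^\times(\A)$ of equal norm, put
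\[
\Theta(g;x,x';\Phi) = \sum_{\gamma \in D} (\omega(g)\Phi)(x^{-1}\gamma x').
\]
Let $\Phi^\circ$ be the product of $\exp(-\pi\tr(\gamma \, {}^t\gamma))$ and the characteristic function of $\widehat R$. Let $f$ be the Hecke-normalised Maass newform of level $d_DN$ corresponding to $\phi$. We have $\|f\|_2 \gtrsim 1$ by \cite{HL}. The explicit form of Shimizu's correspondence states that
\begin{equation}\label{shimizu}
\langle \Theta(\cdot\,;x,x';\Phi^\circ), f \rangle = c_D \vol(K_0(N)) \|f\|_2^2 \, \phi(x)\phi(x'),
\end{equation}
with $c_D \neq 0$ depending only on $D$; see \cite{W}, and \cite[Appendix B]{N1} for general level. We recall the reason. The integral of $\Theta$ in $x'$ against a Hecke--Maass eigenform $\phi_j$ of level $R$ is a Maass form on $\Gamma_0(d_DN)$. By unfolding, its $n$th coefficient for $n \ge 1$ prime to $d_DN$ is a constant times $\vol(K_0(N))\phi_j(x)\lambda_j(n)$. By newform theory it is the corresponding multiple of $f$ if $\phi_j = \phi$, and is orthogonal to $f$ if $\phi_j \perp \phi$.

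We apply (\ref{shimizu}) to $xn(u)$ and $xn(u')$, and average against $e(-u-u')$ over $u,u' \in M^{12}\Z_M$. On the right, $\phi(x)\phi(x')$ becomes $v(x)^2$. On the left, for $p \mid M$, the matrix $n(-u)[\alpha,\delta;b,c]n(u')$ lies in $R_p$ if and only if
\[
\alpha,\delta \in \Z_p, \qquad m^{20} \mid c, \qquad m^{20} \mid b + \alpha u' - \delta u.
\]
We detect the last condition by characters of $m^{12}\Z_p/m^{20}\Z_p$. The average of $\Phi_p^\circ$ is then $m^{-8}\sum_y \Phi_p(y\gamma)$, where $y$ runs over the units modulo $m^8$, and
\[
\Phi_p(\gamma) = e_p(b) \quad \text{if} \quad \alpha \equiv -\delta \equiv 1 \ (m^8), \quad m^{12} \mid b, \quad m^{20} \mid c,
\]
with $\Phi_p(\gamma) = 0$ otherwise. Let $\Phi$ have these factors at $p \mid M$ and agree with $\Phi^\circ$ elsewhere. All $y$ contribute equally to the inner product, because $f$ is fixed by $\mathrm{diag}(y,y^{-1})$.

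Write $f = \sum_{j \bmod Q} f_j$, where $n(u)$ acts on $f_j$ by $\psi(ju)$ for $u \in Q^{-1}\Z_M$. As $\nr\gamma \equiv -1 \pmod Q$ on the support of $\Phi$, we obtain
\[
v(x)^2 = c \, \|f\|_2^{-2} \langle \Theta(\cdot\,;x,x;\Phi), f_{-1} \rangle, \qquad |c| \approx N.
\]

With respect to $D = \Q \oplus D^0$, each local factor of $\Phi$ is a pure tensor, except that $\Phi_2$ is a sum of two, distinguished by the parity of the trace. Hence $\Theta(g;x,x;\Phi) = \sum_{i=0,1} \theta_i(g)\Theta_i(g;x)$, where $\theta_i$ and $\Theta_i$ are theta series for $\Q$ and $D^0$. The Schwartz function defining $\theta_i$ is the characteristic function of $m^8\Z_p$ at $p \mid M$, and is independent of $N$ at the other places. For $\varphi \in \cH_\sigma$, let $\vartheta_i(\varphi) = \int_X \Theta_i(\cdot\,;x)\overline{\varphi(x)} \, dx$. Then
\[
\langle v^2,\varphi \rangle = c \, \|f\|_2^{-2} \sum_{i=0,1} \langle \vartheta_i(\varphi), \overline{\theta_i} f_{-1} \rangle.
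\]
Choose a unit vector $\varphi_\sigma \in \cH_\sigma$ of which $(v^2)_\sigma$ is a multiple. For fixed $i$, the lifts $\vartheta_i(\varphi_\sigma)$ are cusp forms with distinct systems of Hecke eigenvalues, and so are mutually orthogonal. Let $P_{i,\sigma}$ be the projection onto the span of $\vartheta_i(\varphi_\sigma)$. Lemma \ref{rallis} below gives
\[
\|(v^2)_\sigma\|_2^2 \lesssim \widehat k_\infty(t_\sigma) L^S(1/2,\sigma) \, \|f\|_2^{-4} \sum_{i=0,1} \| P_{i,\sigma}(\overline{\theta_i} f_{-1}) \|_2^2.
\]
The Proposition now follows from Bessel's inequality and Lemma \ref{unary}.

\begin{lemma}\label{unary}
We have $\|\overline{\theta_i} f_{-1}\|_2^2 \lesssim Q^{-2} \|f\|_2^2$.
\end{lemma}

\begin{proof}
The function $|\theta_i|$ is invariant under $n(Q^{-1}\Z_M)$, so $\|\overline{\theta_i} f\|_2^2 = \sum_j \|\overline{\theta_i} f_j\|_2^2$. It is also invariant under $\mathrm{diag}(y,y^{-1})$ for $y \in \Z_M^\times$, so the terms with $j = -y^2$ are all equal. It therefore suffices to prove that $\|\overline{\theta_i} f\|_2^2 \lesssim Q^{-1}\|f\|_2^2$.

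Let $g_0$ be $\mathrm{diag}(Q^{-1},Q)$ at the primes dividing $M$ and trivial elsewhere. Then $|\theta_i(g)|^2 = Q^{-1}|\theta_i^*(gg_0)|^2$, where $\theta_i^*$ is a fixed Jacobi theta series. As $|\theta_i^*|^2$ grows at most like the square root of the height, we have $|\theta_i^*|^2 \ll \mathcal E(\cdot,1+\epsilon)$, where $\mathcal E$ is the spherical Eisenstein series. Put $f^*(g) = f(gg_0^{-1})$ and $Z(s) = \int \mathcal E(g,s)|f^*(g)|^2 dg$. We must show that $Z(1+\epsilon) \lesssim \|f\|_2^2$.

Since $f^*$ is fixed by $a(\widehat\Z^\times)$, the integral may be taken over $PGL_2$. It unfolds to
\[
Z(s) = \frac{L^S(s,f \times f)}{\zeta^S(2s)} \prod_{w \in S \cup \{\infty\}} Z_w(s), \qquad Z_w(s) = \iint |W_w(a(y)k)|^2 |y|^{s-1} \, d^\times y \, dk,
\]
where $W_w$ are the local Whittaker functions of $f^*$ and $k$ runs over the standard maximal compact subgroup. The form $f^*$ is fixed by the principal congruence subgroup of level $d_DN$. Hence $W_p(a(y)k) = 0$ unless $|y|_p \le (d_DN)_p$, and so $Z_p(1+\epsilon) \le (d_DN)_p^\epsilon Z_p(1)$. We also have $Z_\infty(1+\epsilon) \ll_A Z_\infty(1)$. The residue of $Z$ at 1 is a constant times $\|f\|_2^2$. We conclude using $L^S(1+\epsilon,f \times f) \lesssim 1$ \cite{L} and $L^S(1,\mathrm{Ad} f) \gtrsim 1$ \cite{HL}.
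\end{proof}

\begin{lemma}\label{rallis}
For $\varphi \in \cH_\sigma$ we have $\|\vartheta_i(\varphi)\|_2^2 \lesssim N^{-2} \, \widehat k_\infty(t_\sigma) L^S(1/2,\sigma) \|\varphi\|_2^2$.
\end{lemma}

\begin{proof}
Let $\Psi$ be the Schwartz function on $D^0(\A)$ that defines $\Theta_i$. Let $G$ act on it by conjugation, and give each $\cO_p \cap D_p^0$ mass 1. The Rallis inner product formula (see \cite{GQT} and \cite[I, \S12]{N2}) states that
\[
\|\vartheta_i(\varphi)\|_2^2 = c_D' \frac{L^S(1/2,\sigma)}{\zeta^S(2)} \int \prod_{w \in S \cup \{\infty\}} \langle h_w\Psi_w,\Psi_w \rangle \cdot \overline{\langle \sigma(h)\varphi,\varphi \rangle} \, dh,
\]
where $h$ runs over $\prod_{w \in S \cup \{\infty\}} G_w$ and $c_D'$ depends only on $D$. The integral is a tensor product of local Hermitian forms on $\cH_\sigma$, and we bound their norms separately.

At infinity, $\langle h\Psi_\infty,\Psi_\infty \rangle$ is a constant times $1/\cosh\rho$, where $\rho$ is the hyperbolic distance by which $h$ moves the base point. By Mehler's integral, its Harish-Chandra transform is a constant times
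\[
\int_1^\infty P_{-1/2+it_\sigma}(y) \frac{dy}{y} = \frac{1}{2\sqrt\pi} \Gamma\big( \tfrac14 + \tfrac{it_\sigma}{2} \big) \Gamma\big( \tfrac14 - \tfrac{it_\sigma}{2} \big).
\]
This is $\ll \widehat k_\infty(t_\sigma)$ by Lemma \ref{HC} and Selberg's bound $|\mathrm{Im}\, t_\sigma| \le 1/4$.

At $p \in S'$ the norm is $\ll p^{O(1)}$. This is clear if $G_p$ is compact. Otherwise, the double coset $K_pa(p^j)K_p$ has volume $\ll p^j$, and on it $\langle h\Psi_p,\Psi_p \rangle \ll p^{-j}$. The matrix coefficients of unit vectors fixed by $R_p^\times$ are $\ll p^{O(1)}p^{-j/5}$ there, by the known bounds towards the Ramanujan conjecture \cite[\S2.5]{MV}.

Now let $p \mid M$, so that $\Psi_p$ is the restriction of $\Phi_p$ to $D_p^0$. Let $J^0$ be the group defined by $\alpha \equiv \delta \equiv 1 \ (m^8)$, $m^{12} \mid b$ and $m^{20} \mid c$. Checking on diagonal and unipotent elements, we see that $J^0$ acts on $\Psi_p$ by a character. Let $\gamma = [\alpha,-\alpha;b,c]$ be in the support of $\Psi_p$, and let $\mu \equiv 1 \ (m^8)$ be the square root of $-\nr\gamma$. The matrix $[1,1;-b/(\alpha+\mu),c/(\alpha+\mu)] \in J^0$ conjugates $\gamma$ to $\mathrm{diag}(\mu,-\mu)$. Hence $\langle h\Psi_p,\Psi_p \rangle$ is supported on $J^0a(\Q_p^\times)J^0$.

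If $y \in \Z_p$ and $h = a(y)^{\pm1}$, the integral over $b$ is a multiple of $\int_{m^{12}\Z_p} e_p((y-1)b) \, db$, which vanishes unless $y \equiv 1 \ (m^8)$. The support is therefore $J^0$, and the norm is at most $\vol(J^0)\|\Psi_p\|_2^2 \ll m^{-80}$. The product of these bounds over $p \mid M$ is $\lesssim N^{-2}$.
\end{proof}

\section{Proof of Proposition \ref{sum}}\label{secsum}

Write $\Sigma_{r,s}$ for the sum over $\gamma$. If $F$ is a function on $\Z_M^4$ of period $M^k$, Poisson summation gives
\begin{equation}\label{poisson}
\sum_\gamma W\Big( \frac{\gamma}{Y} \Big) \beta(\gamma) F(\gamma) = Y^4 \sum_{\eta \in \Z^4} \widehat W\Big( \frac{Y\eta}{BM^k} \Big) \beta^*(\eta) \int_{\Z_M^4} F(\gamma) e(-M^{20-k}\langle \gamma,\eta \rangle) \, d\gamma.
\end{equation}
Here $\beta^*$ has period $B$ and $|\beta^*| \le 1$, and the coordinates of $\eta$ are defined by $\langle \gamma,\eta \rangle = \gamma \cdot \eta/B$.

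\subsection{Long and short sums}

We first compute the local integral in (\ref{poisson}) for $F = \Omega_{r,s}$ and $k = 20$. Put $\eta^* = \eta_1 + \eta_0\iota$. The integral vanishes unless $m^{12} \mid \eta_0'$ and $m^8 \mid \eta_1'$, and then it equals
\[
m^{-20} \int_\Gamma e_p(\kappa\cL(z) - \Im(z\eta^*)) \, dz.
\]
Multiplying $z$ by elements of $1 + m^{10}E$ shows that only the $z$ with $z\eta^* \equiv \kappa \ (m^{10})$ contribute. Thus $\eta^* \in \Gamma$, and the expression is $e_p(-\kappa\cL(\eta^*))$ times a constant of absolute value at most $m^{-40}$.

It follows that $|\Sigma_{r,s}|$ is at most $Y^4M^{-40}$ times the absolute value of a sum of the same kind of length $M^{20}/Y$. In the new sum $\kappa$ is negated, and the roles of $(\alpha,\delta,r)$ and $(b,c,s)$ are exchanged. This preserves the required bound, so we may assume $Y \le M^{10}$.

Next suppose that $Y \le M^8$. If $\Omega_{r,s}(\gamma) \neq 0$, then $\gamma \neq 0$ and $d = \gcd(b,c,M^{12})$ is a multiple of $M^4$. By (F1), for given $\gamma$ this happens on a set of $(r,s)$ of measure $\lesssim dM^{-20}$. In the lattice defined by $d \mid b,c$, sublattices of rank $1,2,3,4$ have covolume at least $1,1,d,d^2$. This lattice therefore has $\ll \rho^2 + \rho^4/d^2$ nonzero points in the ball of radius $\rho$. Hence
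\[
\iint |\Sigma_{r,s}| \, dr \, ds \lesssim \sum_{M^4 \mid d \mid M^{12}} \frac{d}{M^{20}} \Big( Y^2 + \frac{Y^4}{d^2} \Big) \lesssim \frac{Y^2}{M^8}.
\]

\subsection{Differencing}

It remains to treat $M^8 \le Y \le M^{10}$. After dilating $W$ by a factor at most $\rad(N)$, we may assume that
\[
Y = M^6U, \qquad M^2 \mid U \mid M^4.
\]
Put $V = M^8/U$. For fixed $r$ and $s$, we split $\Sigma_{r,s}$ into classes modulo $M^6$. The classes that contribute are indexed by $\gamma_0$ and $\gamma_1$ modulo $M^6$, with $M^4 \mid \gamma_1$. The sum of $g(\gamma_1) = \gcd(\gamma_1/M^4,M^2)$ over these classes is $\lesssim M^8$. Cauchy--Schwarz with the weights $g$ gives
\[
\Big( \iint |\Sigma_{r,s}| \, dr \, ds \Big)^2 \lesssim M^8 \sum_{u \in \Z^4} \sum_{\gamma \in \Z^4} W_u(\gamma/Y) \beta(\gamma + M^6u) \overline{\beta(\gamma)} F_u(\gamma),
\]
where $W_u(y) = W(y + u/U)\overline{W(y)}$ and
\[
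F_u(\gamma) = \iint g(\gamma_1)^{-1} \Omega_{r,s}(\gamma + M^6u) \overline{\Omega_{r,s}(\gamma)} \, dr \, ds.
\]
The function $F_u$ has period $M^{14}$, and we apply (\ref{poisson}) with $k = 14$. In the resulting integral we translate $\gamma$ by $-M^6u/2$ and integrate out $\gamma_0'$ and $\gamma_1'$. Its absolute value is then $M^{-20}\prod_{p \mid M} |I_p(u,\eta)|$, where
\[
I_p(u,\eta) = \iiint (z_1/m^4,m^2)^{-1} e_p(M^6P) \, dz \, dr \, ds.
\]
In this integral $z \in \Gamma$, the variables $r$ and $s$ are subject to
\begin{equation}\label{align}
m^2 \mid u_0', \qquad m^6 \mid u_1', \qquad m^6 \mid \eta_0', \qquad m^2 \mid \eta_1',
\end{equation}
and, with $u_E = u_0 + u_1\iota$, the phase is
\[
P = \kappa M^{-6} \big( \cL(z + M^6u_E/2) - \cL(z - M^6u_E/2) \big) - \Im(z\eta^*).
\]

We have $\widehat W_u(\eta/BV) \lesssim (1+|u|/U)^{-5}(1+|\eta|/V)^{-5}$. These two factors have bounded sums over any class of $u$ modulo $U$ and any class of $\eta$ modulo $V$, respectively. The Chinese remainder theorem and Lemma \ref{count} below now give
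\[
\Big( \iint |\Sigma_{r,s}| \, dr \, ds \Big)^2 \lesssim M^8 \cdot Y^4M^{-20} \cdot M^{-4} = Y^4/Q^2,
\]
which proves the Proposition.

\subsection{The local estimate}

We now fix $p \mid M$. From here on $\lesssim$ hides a factor $(p\log m)^{O(1)}$, and $U$ and $V$ denote their $p$-parts. Thus
\[
UV = m^8, \qquad m^2 \le U \le m^4 \le V \le m^6.
\]

\begin{lemma}\label{count}
Let $\mathcal A$ and $\mathcal B$ run over the classes of $\Z_p^4$ modulo $U$ and $V$, respectively, and put $T(u) = \sum_{\mathcal B} \sup_{\eta \in \mathcal B} |I_p(u,\eta)|$. Then
\[
\sum_{\mathcal A} \sup_{u \in \mathcal A} T(u) \lesssim m^{-4}.
\]
\end{lemma}

We first reduce this to a problem about congruences. For $u = [\alpha,\delta;b,c]$, put
\[
h_a = (\alpha,\delta,m^6), \qquad h_b = (b,c,m^6), \qquad h = \min(h_a,h_b).
\]
We replace $z$ by the variables $\lambda = -\kappa/z_0^2 \in \Z_p^\times$ and $\tau = z_1/z_0 \in m^4\Z_p$, and write $g = (\tau/m^4,m^2)$. Consider the system
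\begin{align}
\eta_0 & \equiv \lambda(u_1 - 2\tau u_0) \pmod{d_1}, \tag{C1} \\
\eta_1 & \equiv \lambda(u_0 - 2\Delta\tau u_1) \pmod{d_2}, \tag{C2} \\
\eta_0' & \equiv \lambda\tau u_0' \pmod{d_3}, \tag{C3} \\
\tau\eta_1' & \equiv -\lambda u_1' \pmod{d_4}. \tag{C4}
\end{align}
When $d_1 = d_2$, the first two congruences say that $\eta^* \equiv \lambda(1 - 2\tau\iota)u_E$.

\begin{lemma}\label{phase}
We have $I_p(u,\eta) \ll \int g^{-1} \, dr \, ds \, d\lambda \, d\tau$, the integral being over the solutions of (\ref{align}) and {\rm (C1)--(C4)}, for each of the following choices of $(d_1,d_2,d_3,d_4)$:
\begin{enumerate}[\rm (i)]
\item $(m^7,m^7,m^7,m^7)$, for any $u$;
\item $(m^6,m^8,m^8,m^8)$, if $m^2 \mid h_b$;
\item $(m^8,m^8,m^8,m^8)$, if $m^2 \mid h$;
\item $(m^6,m^6,m^6,m^4h_b)$, if $m^2 \mid h$.
\end{enumerate}
\end{lemma}

\begin{proof}
Replace $(z_0,z_1,r,s)$ by $(z_0+w_1, z_1+w_2, r(1+w_3), s(1+w_4))$, and average over $w_j \in (m^{14}/d_j)\Z_p$. By (F2), this preserves the domain of integration and the weight. Only $P$ modulo $m^{14}$ matters, and
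\[
P = P_0 + \tfrac{1}{12}\kappa M^{12} \Im\big( (u_E/z)^3 \big) + \cdots, \qquad P_0 = \kappa\frac{u_1z_0 - u_0z_1}{z_0^2 - \Delta z_1^2} - z_0\eta_0 - z_1\eta_1.
\]
As $m^4 \mid w_j$, the terms after $P_0$ are unchanged modulo $m^{14}$. The expansion of $P_0$ in $w$ has integral coefficients. Up to a unit, the coefficient of $w_j$ is the difference of the two sides of (C$j$). This holds modulo $m^8$ because $m^8 \mid z_1^2$, and for $j = 4$ it holds modulo $m^{14}$ because $m^6 \mid u_1'$. It remains to check that the nonlinear terms vanish modulo $m^{14}$.

In case (i) this is clear. In case (ii) we may assume, by (i), that $m^2 \mid \eta_0,\eta_0'$ for all $r$. Then $u_0',u_1,u_1',\eta_0,\eta_0',\eta_1'$ and $z_1$ all vanish modulo $m^2$, so the only quadratic term that survives modulo $m^2$ is a multiple of $w_1w_2$. This suffices, as $m^8 \mid w_1$ and $m^6 \mid w_j$ for all $j$.

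In cases (iii) and (iv) we may assume, by (i), that $m^2 \mid \eta$. Every coefficient of $P_0$ is then divisible by $m^2$. This settles (iii), and all the terms in (iv) except the powers of $w_4$. Their coefficients are combinations of $u_1,u_1',z_1\eta_1,z_1\eta_1'$, and so are divisible by $h_b$. Since $m^{14} \mid h_bw_4^2$, they also vanish.
\end{proof}

\begin{proof}[Proof of Lemma \ref{count}]
We divide the $u$ with $T(u) \neq 0$ into $\lesssim 1$ sets according to $h_a$, $h_b$, and the invariant $\nu$ of Case 4. For each set, we multiply a bound for $T(u)$ by the number of classes $\mathcal A$ that meet it.

To bound $T(u)$, we fix some of $r,s,\lambda,\tau$ or confine them to residue classes. We multiply the number of $\mathcal B$ containing a solution $\eta$ by the largest weighted measure of the solutions for one $\eta$. We then integrate or sum over the choices made. By (\ref{align}) and (F1), the variable $s$ always lies in a set of measure $\ll h_b/m^6$ depending only on $u$. If $d_4 = m^8$ and $s$ and $\tau$ are fixed, then by (\ref{align}) and (C4) the class of $\lambda$ modulo $m^2$ determines $\eta_1'$ modulo $m^4/g$.

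\medskip
\noindent {\it Case 1: $U \mid h$.} There is only one class $\mathcal A$. Use (iv), and fix all four variables. Then $\eta_0,\eta_1,\eta_0'$ are determined modulo $m^6$, and there are at most $m^2(\tau,m^{10})/h_b$ choices for $\eta_1'$ modulo $m^6$. As $\int (\tau,m^{10}) \, d\tau \lesssim 1$, we obtain $T(u) \lesssim m^{-4}$.

\medskip
\noindent {\it Case 2: $m^2 \le h < U$.} Use (iii), and fix $r,s,\tau$. We have $V \mid \eta_0'$. The class of $\lambda$ modulo $V/m^2$ determines $\eta_0$ and $\eta_1$ modulo $V$, and $\eta_1'$ modulo $m^4/g$. So at most $V^2g/m^6$ classes $\mathcal B$ occur. For each $\eta$, (C1) and (C2) confine $\lambda$ to a set of measure at most $(u_0,u_1,m^8)/m^8$.

The integral of $(u_0,u_1,m^8)$ over the $r$ and $s$ with $m^6 \mid u_1'$ is $\lesssim hh_b/m^6$. Indeed, this follows from (F1) if $h = h_a$, and otherwise $(u_1,m^6) = h$. Since $\tau$ ranges over a set of measure $m^{-4}$, we have $T(u) \lesssim V^2m^{-24}hh_b$. In particular,
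\begin{equation}\label{mid}
T(u) \lesssim V^2m^{-26}h^2h_b.
\end{equation}
The number of $\mathcal A$ is at most $(U/h)^2\max(1,U/h_b)^2$. As $m^2 \le h_b \le m^6$, the total is
\begin{equation}\label{total}
\lesssim m^{-10}\max(h_b,U^2/h_b) \le m^{-4}.
\end{equation}

\medskip
\noindent {\it Case 3: $h < m^2 \le h_b$.} It suffices to prove (\ref{mid}), as (\ref{total}) then applies again. Use (ii), and put $d = \min(h_b,m^4)$. Fix $s$ and $\tau$, and confine $r$ to a class modulo $m^6/d$. By (F1) there are $\ll hm^4/d$ such classes with $m^2 \mid u_0'$. On each of them $(u_0,m^2) = h$, and $u_0$ is constant modulo $m^8/d$ by (F2).

By (C2) we have $\eta_1 \equiv \lambda u_0 \ (m^6)$, so $\eta_1$ takes at most $V/h$ values modulo $V$. Each value determines $\lambda$ modulo $\min(V,m^8/d)/h$, and hence modulo both $m^2$ and $V/d$. It therefore determines $\eta_1'$ modulo $m^4/g$, and also $\eta_0$ modulo $V$ by (C1). Since $d \mid \eta_0$ and $m^6 \mid \eta_0'$, the values of $\eta_0$ and $\eta_0'$ modulo $m^6$ do not depend on $r$ within its class. So at most $V^2g/hm^4$ classes $\mathcal B$ occur.

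Now fix $\eta$, and let $\lambda_0$ be the value of $\lambda$ in one solution. All solutions have $\lambda \equiv \lambda_0 \ (m^2)$, so (C3) becomes $m^8 \mid (\eta - \lambda_0\tau u)_0'$. By (C1),
\[
\big( (\eta - \lambda_0\tau u)_0, m^6 \big) = d', \qquad \text{where } d' = (u_1 - 3\tau u_0, m^6).
\]
Thus $r$ lies in a set of measure $\ll d'/m^8$. This follows from (F1) if $d' < m^6$, and holds for the whole class of $r$ if $d' = m^6$. For each $r$, (C2) confines $\lambda$ to a set of measure at most $h/m^8$.

Finally, $\int (d'/d) \, d\tau \lesssim h/m^4$. Indeed, $d' = d$ if $h_b < m^4$. Otherwise $d = m^4$, and for each $j \mid m^6$ the $\tau$ with $j \mid d'$ have measure at most $3h/j$. Altogether,
\[
T(u) \ll \frac{h_b}{m^6} \cdot \frac{hm^4}{d} \cdot \frac{V^2}{hm^4} \cdot \frac{h}{m^{16}} \sup_{r,s} \int d' \, d\tau \lesssim V^2m^{-26}h^2h_b.
\]

\medskip
\noindent {\it Case 4: $h_b < m^2$.} Use (i), and put
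\[
h_* = \min(h_a,m^2), \qquad \mu = \min(m^7,m^8/h_b), \qquad \nu = \big( (\alpha\delta - \Delta bc)/h, \ \mu/m^4 \big).
\]
At any solution, (\ref{align}) and (C1) show that $b,c,u_1$ and $\eta_0$ all have the same valuation as $h_b$, and that $(u_0,u_1) = h$. Moreover $u_0^2 - \Delta u_1^2 \equiv \alpha\delta - \Delta bc \ (m^4)$. The module $u_E(\Z_p + m^4E)$ therefore has elementary divisors $h$ and $m^4n$, where $n \le \infty$ satisfies $\min(n,\mu/m^4) = \nu$.

Confine $r$ to a class modulo $V/h_b$ and $s$ to a class modulo $m^6/h_b$. By (F1) there are $\ll h_*V/m^2h_b$ choices. On each of them, (F2) shows that $u_E$, $\eta^*$ and $\eta_0'$ are constant modulo $V$, and $\eta_1'$ is constant modulo $m^2$. We have $V \mid \eta_0'$, $m^2 \mid \eta_1'$, and $\eta^* \in u_E(\Z_p + m^4E) + VE$. The number of $\mathcal B$ that occur for each choice is therefore at most
\[
\frac{V}{m^2} \cdot \frac{V}{h} \max\Big( 1, \frac{V}{m^4\nu} \Big).
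\]

Now fix $\eta$. By (\ref{align}) and (F1), the pair $(r,s)$ lies in at most four classes modulo $m^6/h_b$. On each of these, $u_E$ and $\eta^*$ are constant modulo $\mu$. Hence (C1) and (C2) confine $(\lambda,\tau)$ to a set of measure $\ll h\nu/\mu^2 \le h\nu h_b/m^{14}$. For each $(\lambda,\tau)$, (C3), (C4) and (F1) confine $(r,s)$ to a set of measure $\ll h_b^2/m^{14}$. Multiplying these bounds, we find
\[
T(u) \ll h_*h_b^2V^4m^{-36}\max(1,\nu U/m^4) \le h_*h_b^2V^4m^{-36}\min(\nu,U).
\]

As $U^4V^4 = m^{32}$, it remains to show that the number of $\mathcal A$ is
\[
\lesssim \frac{U^4}{h_*h_b^2\min(\nu,U)}.
\]
If $h_a < h_b$, then $\nu = h_* = h_a$ and the trivial bound $U^4/(h_ah_b)^2$ suffices. Otherwise $h = h_b \le h_*$, and there are at most $U^3/h_*^2h_b$ choices for $\alpha,\delta,b$ modulo $U$. Given these, the condition $h\nu \mid \alpha\delta - \Delta bc$ determines $\Delta c$ modulo $\min(\nu,U)$. As $p^{40} \nmid \Delta$, this leaves $\lesssim U/\min(\nu,U)$ choices for $c$ modulo $U$, as required.
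\end{proof}

\begin{thebibliography}{GQT}

\bibitem[AT]{AT} E. Assing, R. Toma, {\it The orbit method in number theory through the sup-norm problem for $GL(2)$}, arXiv:2503.06224.

\bibitem[B]{B} V. Blomer, {\it Epstein zeta-functions, subconvexity, and the purity conjecture}, J. Inst. Math. Jussieu 19 (2020).

\bibitem[BKY]{BKY} V. Blomer, R. Khan, M. Young, {\it Distribution of mass of holomorphic cusp forms}, Duke Math. J. 162 (2013).

\bibitem[GQT]{GQT} W. T. Gan, Y. Qiu, S. Takeda, {\it The regularized Siegel--Weil formula (the second term identity) and the Rallis inner product formula}, Invent. Math. 198 (2014).

\bibitem[G]{G} J. Guo, {\it On the positivity of the central critical values of automorphic $L$-functions for $GL(2)$}, Duke Math. J. 83 (1996).

\bibitem[HB]{HB} D. R. Heath-Brown, {\it Hybrid bounds for Dirichlet $L$-functions}, Invent. Math. 47 (1978).

\bibitem[HL]{HL} J. Hoffstein, P. Lockhart, {\it Coefficients of Maass forms and the Siegel zero}, Ann. of Math. 140 (1994).

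\bibitem[HNS]{HNS} Y. Hu, P. Nelson, A. Saha, {\it Some analytic aspects of automorphic forms on $GL(2)$ of minimal type}, Comment. Math. Helv. 94 (2019).

\bibitem[HS]{HS} Y. Hu, A. Saha, {\it Sup-norms of eigenfunctions in the level aspect for compact arithmetic surfaces, II: newforms and subconvexity}, Compos. Math. 156 (2020).

\bibitem[IS]{IS} H. Iwaniec, P. Sarnak, {\it $L^\infty$ norms of eigenfunctions of arithmetic surfaces}, Ann. of Math. 141 (1995).

\bibitem[KNS]{KNS} I. Khayutin, P. Nelson, R. Steiner, {\it Theta functions, fourth moments of eigenforms and the sup-norm problem II}, Forum Math. Pi 12 (2024).

\bibitem[KS]{KS} I. Khayutin, R. Steiner, {\it Theta functions, fourth moments of eigenforms, and the sup-norm problem I}, arXiv:2009.07194.

\bibitem[L]{L} X. Li, {\it Upper bounds on $L$-functions at the edge of the critical strip}, Int. Math. Res. Not. (2010).

\bibitem[M]{M} S. Marshall, {\it Local bounds for $L^p$ norms of Maass forms in the level aspect}, Algebra Number Theory 10 (2016).

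\bibitem[MV]{MV} P. Michel, A. Venkatesh, {\it The subconvexity problem for $GL_2$}, Publ. Math. IH\'ES 111 (2010).

\bibitem[Mi]{Mi} D. Mili\'cevi\'c, {\it Sub-Weyl subconvexity for Dirichlet $L$-functions to prime power moduli}, Compos. Math. 152 (2016).

\bibitem[N1]{N1} P. Nelson, {\it Evaluating modular forms on Shimura curves}, Math. Comp. 84 (2015); arXiv:1210.1243.

\bibitem[N2]{N2} P. Nelson, {\it Quantum variance on quaternion algebras, I and II}, arXiv:1601.02526 and arXiv:1702.02669.

\bibitem[N3]{N3} P. Nelson, {\it Microlocal lifts and quantum unique ergodicity on $GL_2(\Q_p)$}, Algebra Number Theory 12 (2018).

\bibitem[N4]{N4} P. Nelson, {\it Bounds for twisted symmetric square $L$-functions via half-integral weight periods}, arXiv:1912.06004.

\bibitem[Sa]{Sa} A. Saha, {\it Sup-norms of eigenfunctions in the level aspect for compact arithmetic surfaces}, Math. Ann. 376 (2020).

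\bibitem[W]{W} T. Watson, {\it Rankin triple products and quantum chaos}, arXiv:0810.0425.

\end{thebibliography}

\end{document}
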